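\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\bH}{\mathbb H}\newcommand{\G}{\Gamma}\newcommand{\ba}{\backslash}
\newcommand{\e}{\epsilon}\newcommand{\ve}{\varepsilon}\newcommand{\h}{\mathfrak h}
\newcommand{\U}{\mathcal U}\newcommand{\cZ}{\mathcal Z}\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}\newcommand{\cM}{\mathcal M}\newcommand{\cC}{\mathcal C}
\newcommand{\lap}{\lessapprox}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}\newcommand{\PSL}{\operatorname{PSL}}

\begin{document}

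\title[Closed horocycles beyond the square-root barrier]
{Equidistribution of closed horocycles beyond the square-root barrier for geometrically finite surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a non-elementary geometrically finite hyperbolic surface of infinite area, we expand the integral of a test function over a closed horocycle of height $y$ up to an error $O(y^{1/2+\eta})$, with $\eta>0$. Cusps are allowed. The proof rests on an uncertainty principle for limit sets with parabolic points. It also gives an essential spectral gap for every such surface, which Bourgain and Dyatlov had proved for surfaces without cusps.
\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be a finitely generated, torsion-free, non-elementary discrete subgroup of $G=\PSL_2(\R)$. Assume that $S=\G\ba\bH^2$ has infinite area. Denote the limit set by $\Lambda$ and the critical exponent by $\delta<1$. Put
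$$n_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad a_y=\begin{pmatrix}\sqrt y&0\\0&1/\sqrt y\end{pmatrix},\quad k_\vartheta=\begin{pmatrix}\cos\vartheta&\sin\vartheta\\-\sin\vartheta&\cos\vartheta\end{pmatrix},$$
and let $N=\{n_x\}$ and $K=\{k_\vartheta\}$. Suppose that the horocycle $\G\ba\G N$ is closed, that is, $\infty$ is a parabolic point of $\G$ or lies outside $\Lambda$. We study, as $y\to0$,
$$\psi^N(a_y)=\int_{(N\cap\G)\ba N}\psi(n_xa_y)\,dx,\qquad\psi\in C_c^\infty(\G\ba G).$$

For lattices, Zagier \cite{Za} and Sarnak \cite{Sa} analysed this integral by means of Eisenstein series. In infinite area its leading term comes from the work of Roblin \cite{Ro}. The Laplacian $\Delta$ of $S$ has finitely many eigenvalues \cite{LP}. We write the distinct ones as $s_j(1-s_j)$ with $\delta=s_0>s_1>\dots>\frac12$; there are none if $\delta\le\frac12$. For $\delta>\frac12$, Lee and Oh \cite{LO} proved
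\begin{equation}\label{lo}
\psi^N(a_y)=\kappa_\G\,m^{\rm BR}_N(\psi)\,y^{1-\delta}+O\big(\cS_3(\psi)\,y^{1-\delta+2{\bf s}/5}\big).
\end{equation}
Here $m_N^{\rm BR}$ is the Burger--Roblin measure, $\kappa_\G>0$, and $\cS_m$ is the $L^2$-Sobolev norm of order $m$. The number ${\bf s}$ is anything below $\delta-s_1$, where $s_1=\frac12$ if there is only one eigenvalue.

Mohammadi and Oh \cite{MO} treated higher dimensions. The loss of the factor $2/5$ was removed by Edwards \cite{Ed} for long horocycle arcs and by Edwards and Oh \cite{EO} for mixing. These arguments use the $L^2$-spectrum, and they stop at the size $y^{1/2}$ attached to the continuous spectrum.

\medskip
\noindent{\bf Equidistribution beyond the continuous spectrum:}
The resolvent $R(s)=(\Delta-s(1-s))^{-1}$ continues meromorphically from $\Re s>\frac12$. Its poles are called resonances.

\begin{thm}\label{main}
There are $\eta>0$ and distributions $c_j,c_*$ on $\G\ba G$ such that for all $\psi\in C_c^\infty(\G\ba G)$ and $0<y\le1$,
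$$\psi^N(a_y)=\sum_jc_j(\psi)\,y^{1-s_j}+c_*(\psi)\,y^{1/2}+O\big(\cS_2(\psi)\,y^{1/2+\eta}\big).$$
The implied constant depends only on $\G$ and on a compact set containing $\supp\psi$. If $\delta>\frac12$ then $c_0=\kappa_\G m_N^{\rm BR}$. We have $c_*=0$ unless $\frac12$ is a resonance.
\end{thm}

The same proof gives the following.

\begin{thm}\label{gap}
For some $\eta>0$, the surface $S$ has only finitely many resonances in $\Re s>\frac12-\eta$.
\end{thm}

\begin{rmk}\rm
\begin{enumerate}
\item When $S$ has no cusps, Theorem \ref{gap} is due to Bourgain and Dyatlov \cite{BD}; see \cite{Na} for $\delta\le\frac12$ and \cite{CD} for recent progress. In that case Theorem \ref{main} is what one expects from their resolvent bound. The main point here is to allow cusps, which force $\delta>\frac12$. To our knowledge, resonance-free regions for infinite-area surfaces with cusps were known only near $\Re s=\delta$ (see \cite{LiP}) or in the absence of trapping \cite{Da}.
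\item Infinite area is used in an essential way. For $\PSL_2(\Z)$, an error $O(y^{1/2+\eta})$ amounts to a zero-free strip for the Riemann zeta function \cite{Za}.
\item We do not find the best $\eta$. Ours comes from a compactness argument and is not effective. A conjecture of Jakobson and Naud \cite{JN} suggests an error $O(y^{1-\delta/2-\e})$ once finitely many resonances are included. This remains open, even without cusps.
\end{enumerate}
\end{rmk}

\medskip
\noindent{\bf Smooth orbital counting:}
Let $e_1=(1,0)^t$. The space $(\R^2-\{0\})/\pm$ is a model of the light cone of a ternary form.

\begin{cor}\label{count}
For $F\in C_c^\infty((\R^2-\{0\})/\pm)$ there are numbers $c_j(F)$, $c_*(F)$ such that, as $R\to\infty$,
$$\sum_{v\in\G e_1}F(v/R)=\sum_jc_j(F)R^{2s_j}+c_*(F)R+O(R^{1-2\eta}).$$
\end{cor}

\medskip
\noindent{\bf On the proof:}
As in \cite{Za,Sa}, we need to bound Eisenstein series to the left of the critical line. The idea of doing so by a fractal uncertainty principle is due to Dyatlov and Zahl \cite{DZa}. We work on the boundary, as Dyatlov and Zworski do in \cite{DZw}. The principle of \cite{BD} requires porous sets. Near a parabolic point $\Lambda$ looks like $\{1/n\}$, which is not porous, and the principle fails. We show that each long excursion into a cusp nevertheless gives a power saving, because the progression $\{1/n\}$ is curved. The remaining scales are handled by Beurling's gap theorem.

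A related obstruction, and a nonlinear uncertainty principle, appear in the work of Cohen, Li and Tao on surfaces of finite area \cite{CLT}. For an elementary proof of the porous principle see \cite{Si}. We use no result from these two papers.

\section{The limit set and the Eisenstein distribution}

For $Z\subset\R$, let $Z(\rho)$ be its closed $\rho$-neighborhood. We will use van der Corput's estimate: if $a$ is supported in an interval on which $|\varphi''|\ge\lambda$, then
\begin{equation}\label{vdc}
\Big|\int ae^{i\varphi}dx\Big|\ll\lambda^{-1/2}\|a'\|_1 .
\end{equation}

If $\G$ has cusps, choose for each cusp an element $\sigma\in G$ with $\sigma^{-1}\G\sigma\cap N=\{n_j:j\in\Z\}$, and put $\cZ=\Z$. Otherwise choose a single $\sigma$ with $\sigma\infty\notin\Lambda$, and put $\cZ=\{0\}$. We call these elements \emph{charts}, and write $\T=\R/\cZ$ and $\Lambda^\sigma=\sigma^{-1}\Lambda\cap\R$.

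Any two of the horoballs $\gamma\sigma\{\Im z>1\}$, $\gamma\in\G$, are disjoint or equal. This is Shimizu's lemma in the first case, and is arranged by rescaling $\sigma$ in the second. Recall that disjoint horoballs of diameters $D,D'$ have base points at least $\sqrt{DD'}$ apart.

Suppose that $g=\sigma^{-1}\gamma\sigma_0$ does not fix $\infty$, where $\sigma,\sigma_0$ are charts. Let $q$ be the absolute value of its lower left entry, and put $\theta=g\infty$ and $p=g^{-1}\infty$. Then $q\ge1$, the horoball at $\theta$ has diameter $q^{-2}$, and
\begin{equation}\label{mob}
(gz-\theta)(z-p)=-q^{-2}.
\end{equation}

Define the height by $\h(z)=\max(1,\sup_{\sigma,\gamma}\Im\sigma^{-1}\gamma z)$ if there are cusps, and by $\h=1$ if not. Then $\log\h$ is $\G$-invariant and $1$-Lipschitz. By geometric finiteness, for each $z$ within bounded distance of the convex hull of $\Lambda$ there are $\sigma,\gamma$ with $\Im\sigma^{-1}\gamma z\asymp\h(z)$.

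\begin{lem}\label{thin}
There is $\kappa\in(0,1)$ such that for $g\in G$, $x\in\R$ and $0<\rho\le r$,
$$\big|(g\Lambda)(\rho)\cap[x-r,x+r]\big|\ll r\,\big(\h(g^{-1}(x+ir))\,\rho/r\big)^\kappa .$$
\end{lem}

\begin{proof}
Let $V(z,\rho)$ be the measure of the $\rho$-neighborhood of $\Lambda$, both taken in the visual metric from $z$. It suffices to show that $V(z,\rho)\ll(\h(z)\rho)^\kappa$. The box dimension of $\Lambda$ is $\delta<1$ \cite{SU}. So for some $\kappa_0\in(0,1)$ we have $V(z,\rho)\ll\rho^{\kappa_0}$ on compact subsets of $S$.

Let $z=\sigma(x_0+iJ)$ lie in a cusp, with $J\rho$ small, and put $\Theta=(J\rho)^{-1/4}$. The visual length element is a multiple of $J\,dx/(J^2+(x-x_0)^2)$. The set $|x-x_0|>\Theta J$ has measure $O(1/\Theta)$. Elsewhere the neighborhood lies in the periodic set $\Lambda^\sigma(C\Theta^2J\rho)$, whose density is $O((J\rho)^{\kappa_0/2})$. This covers the convex hull.

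If $z$ is outside the hull, its nearest point $z'$ in the hull lies in a fixed compact subset of $S$. Points of $\Lambda$ are closer together seen from $z$ than from $z'$, up to a constant. Hence $V(z,\rho)\ll V(z',\rho)$.
\end{proof}

For a cusp chart $\sigma$ and $B\ge1$, we can therefore fix a function $0\le\Omega_B\le1$ on $\R/\Z$ with
\begin{equation}\label{omega}
\Omega_B=1\text{ on }\Lambda^\sigma(1/B),\qquad|\supp\Omega_B|\ll B^{-\kappa},\qquad|\Omega_B^{(j)}|\ll_jB^j.
\end{equation}
The $n$-th Fourier coefficients of $\Omega_B$ and $\Omega_B^2$ are $O((1+|n|/B)^{-10})$.

Let $V_s$ be the space of smooth even functions on $\R^2-\{0\}$ that are homogeneous of degree $-2s$. We take their norms on the unit circle, and write $t=\Im s$. Let $v_0$ be a vector whose direction is parabolic or outside $\Lambda$. For $\Re s>1$ define the \emph{Eisenstein distribution}
$$w_s(f)=\sum_{v\in\G v_0/\pm}f(v),\qquad f\in V_s .$$

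We use the following facts about the resolvent (\cite{GZ}, \cite[Ch.~6--8]{Bo}). Let $d_S$ be the distance to a base point of $S$. The family $R(s):e^{-d_S/2}L^2\to e^{d_S/2}L^2$ is meromorphic in $\Re s>0$. Its poles in $\Re s\ge\frac12$ are simple, and they are the $s_j$ and possibly $\frac12$.

\begin{prop}\label{cont}
There is an absolute constant $k_0$ such that $w_s$ continues meromorphically to $0<\Re s<3$ as a distribution of order $k_0$. Its poles are poles of $R(s)$, and have no larger order.
\end{prop}

\begin{proof}
After conjugating, $v_0=e_1$. The Poisson transform of $w_s$ is $E(z,s)=\sum_{(N\cap\G)\ba\G}\Im(\gamma z)^s$. Let $\chi$ be a smooth cutoff to a small cusp or half-disc neighborhood of $\infty$. For $\Re s>1$ one has the usual identity
\begin{equation}\label{eis}
E=\chi y^s-R(s)[\Delta,\chi]y^s .
\end{equation}
The function $[\Delta,\chi]y^s$ is either compactly supported, or is $O(y^{\Re s+1})$ with bounded support away from $\Lambda$. So it lies in $e^{-d_S/2}L^2$ for $\Re s>0$, and \eqref{eis} continues $E$. The mean value property gives $|E(z,s)|\ll e^{C\operatorname{dist}(z,i)}$ with $C$ absolute. This holds locally uniformly in $s$ after clearing poles.

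In the disc model, the $\ell$-th Fourier coefficient of $E$ on the circle of radius $r$ is a constant times $\hat w_s(\ell)\,p_\ell(r,s)$, where
$$p_\ell(r,s)=\int_{-\pi}^\pi\Big(\frac{1-r^2}{|1-re^{i\vartheta}|^2}\Big)^se^{i\ell\vartheta}d\vartheta .$$
For $\Re s>0$ and small $r>0$ we have $p_\ell(r,s)\neq0$. This continues each $\hat w_s(\ell)$. Integrating by parts once and rescaling, we find that as $|\ell|\to\infty$,
$$|\ell|^{1-s}p_\ell(1-u/|\ell|,s)\to\int_\R\Big(\frac{2u}{u^2+x^2}\Big)^se^{ix}dx$$
locally uniformly in $s$. The limit is a nonzero multiple of $K_{s-1/2}(u)$, so it does not vanish for large $u$. Thus $|\hat w_s(\ell)|\ll(1+|\ell|)^{C+1}$.
\end{proof}

For a chart $\sigma$, write $f^\sigma(x)=f(\sigma(x,1)^t)$. When $f^\sigma$ has compact support, put $w_s^\sigma(f^\sigma)=w_s(f)$. Then $w^\sigma_s$ is $\cZ$-periodic, and we regard it as a compactly supported distribution on $\T$. If $g$ is as in \eqref{mob} and $\phi\in C_c^\infty(\R)$ vanishes near $p$, then $\G$-invariance gives
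\begin{equation}\label{inv}
w_s^{\sigma_0}(\phi)=w_s^\sigma\big(|q(x-\theta)|^{-2s}\phi(g^{-1}x)\big).
\end{equation}

If $\phi$ is supported in a fixed bounded interval and vanishes on $\Lambda^\sigma(\rho)$, then
\begin{equation}\label{off}
|w_s^\sigma(\phi)|\ll\rho^{-1}\|\phi\|_\infty .
\end{equation}
Indeed, the sum defining $w_s$ is then empty if $v_0$ is parabolic. Otherwise each $v\in\G v_0$ has $|v|\gg1$ and direction within $O(|v|^{-2})$ of $\Lambda$. Only vectors with $|v|^2\ll1/\rho$ contribute, and their directions are $\gg\rho$ apart. Both \eqref{inv} and \eqref{off} persist under continuation.

\section{An uncertainty principle for limit sets with cusps}

Let $g_1,g_2\in G$, and let $X\subset g_1\Lambda\cap\R$ and $Y\subset g_2\Lambda\cap\R$ be arbitrary subsets. The \emph{profiles} of $x\in X$ and $\xi\in Y$ are the $1$-Lipschitz functions
$$h_x(u)=\log\h(g_1^{-1}(x+ie^{-u})),\qquad h_\xi(u)=\log\h(g_2^{-1}(\xi+ie^{u})).$$
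By the spectrum of a function we mean the support of its Fourier transform. For $a\le b$, let $\U(a,b)=\U_{X,Y}(a,b)$ be the supremum of $\|f\|_{L^2(X(e^{-b}))}$ over all $f$ with $\|f\|_2=1$ and spectrum in $Y(e^a)$. Constants in this section do not depend on $g_1,g_2,X,Y$.

\begin{thm}\label{fup}
There are $\ve_1,\beta_1>0$ such that if all profiles are at most $\ve_1(b-a)$ on $[a,b]$, then $\U(a,b)\le2e^{-\beta_1(b-a)}$.
\end{thm}

Clearly $\U\le1$, and $\U$ decreases as the window $[a,b]$ grows. It is subadditive in $X$ and in $Y$, and is unchanged if either set is translated or reflected. Dilating $X$ and $Y$ inversely shifts the window and the profiles. Exchanging $X$ and $Y$ reverses them. The next lemma is standard (cf.\ \cite{BD,DJ}).

\begin{lem}\label{sub}
For $a\le b\le c$,
$$\U(a,c)\ll\U(a,b)\,\U(b,c),\qquad\U_{X,Y}(a,b)\ll\sup_{|I|=e^{-a}}\U_{X\cap I,Y}(a,b),$$
where $I$ runs over intervals.
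\end{lem}

\begin{proof}
Covering by translates shows that enlarging either neighborhood by a factor $n$ multiplies $\U$ by $O(n)$. Fix a Schwartz function $\zeta\ge0$ with spectrum in $[-1,1]$ and $\zeta\ge1$ on $[-2,2]$.

For the first bound take $b=0$ and $\Psi=1_{X(1)}*\zeta$. Then $1_{X(1)}\le\Psi\ll\sum_nn^{-3}1_{X(n)}$. If $f$ has spectrum in $Y(e^a)$, then $\Psi f$ has spectrum in $Y(2)$. Hence
$$\|f\|_{L^2(X(e^{-c}))}\ll\U(0,c)\|\Psi f\|_2\ll\U(0,c)\,\U(a,0)\|f\|_2 .$$
For the second bound take $a=0$, apply the definition to each $\zeta(\cdot-n)f$ with $n\in\Z$, and sum the squares.
\end{proof}

\begin{lem}\label{exc}
There are $\tau,c>0$ with the following property. Suppose that all profiles are at most $(1+\tau)\ell$ on $[v-3\ell,v+3\ell]$. Suppose also that $h_x(v)\ge(1-\tau)\ell$ for all $x\in X$, or that the same holds for all points of $Y$. Then $\U(v-3\ell,v+3\ell)\ll e^{-c\ell}$.
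\end{lem}

\begin{proof}
We may assume that the hypothesis holds for $X$, that $v=0$, and that $M=e^\ell$ is large. Let $\tau\le\tau'\le\frac1{10}$.

Consider a point $x$ of either set with $h_x(0)\ge(1-\tau')\ell$. The cusp horoball containing $x+i$ is not based at $\infty$, since the height at $x+iM^3$ would then be too large. Let $p$ be its base point and $D$ its diameter. Inside it, the height at $x+iy$ is $Dy/((x-p)^2+y^2)$. Compare $y=1$ with the point of $[M^{-3},M^3]$ nearest to $|x-p|$. This gives
\begin{equation}\label{peak}
M^{-2\tau'}\ll|x-p|\ll M^{2\tau'},\qquad M^{1-\tau'}\le D\ll M^{1+5\tau'} .
\end{equation}
In particular, these base points are $M^{1-\tau'}$-separated.

We bound $\U(-\ell,2\ell)$. Apply \eqref{peak} to $X$ with $\tau'=\tau$, and use Lemma \ref{sub} and subadditivity. At the cost of a factor $M^{O(\tau)}$, we may assume that all $x\in X$ have the same $p$, and that $x-p$ has a fixed sign and $|x-p|\in[d,2d]$, where $M^{-2\tau}\ll d\ll M^{2\tau}$. For $f$ with spectrum in $Y(1/M)$, Schur's test gives
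\begin{equation}\label{schur}
\Big|\int\Psi|f|^2\Big|\le\|f\|_2^2\,\sup_{\xi}\int_{Y(1/M)}\big(|\hat\Psi(\xi-\xi')|+|\hat\Psi(\xi'-\xi)|\big)d\xi' .
\end{equation}
We split $Y$ into two parts.

Suppose first that $h_\xi(0)\le(1-\tau')\ell$ on $Y$. By Lemma \ref{thin}, the set $Y(1/M)$ has measure $O(M^{-\kappa\tau'})$ in each unit interval. Taking for $\Psi$ a bump of width $O(M^{2\tau})$ about $p$, we get $\U^2\ll M^{2\tau-\kappa\tau'}$.

Suppose next that $h_\xi(0)>(1-\tau')\ell$ on $Y$. By \eqref{peak}, the set $Y(1/M)$ has measure $O(M^{3\tau'}(1+R/M))$ in each interval of length $R$. For some $x_1$ and $\sigma$, the map $x\mapsto x_1-D/(x-p)$ sends $X$ into $\Lambda^\sigma$. Put $B=M^{1/10}$. For small $\tau$, the indicator of $X(M^{-2})$ is at most
$$\chi\big((x-p)/d\big)\,\Omega_B\big(x_1-D/(x-p)\big),$$
where $0\le\chi\le1$ is a fixed bump supported on one side of $0$.

Expand $\Omega_B$ in its Fourier series. The constant term contributes $O(B^{-\kappa})$ to $\U^2$. For $n\ne0$ let $\Psi_n(x)=\chi((x-p)/d)e^{-2\pi inD/(x-p)}$. By \eqref{vdc}, $|\hat\Psi_n|\ll(|n|M)^{-1/2}M^{O(\tau)}$. Integration by parts gives $|\hat\Psi_n(\xi)|\ll d^{-1}\xi^{-2}$ for $|\xi|\ge C|n|D/d^2$. So the supremum in \eqref{schur} is $O(|n|^{1/2}M^{-1/2+O(\tau')})$ for $\Psi_n$. Summing over $n$, we obtain
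$$\U^2\ll M^{-\kappa/10}+M^{-7/20+O(\tau')}.$$
It remains to choose $\tau'$ small, and then $\tau$ much smaller.
\end{proof}

Put $\ve_0=\min(\tau/4,1/100)$. Fix a slope $0<\ve\le\ve_0$ and a window $[-L,L]$. The \emph{type} of a point with profile $h$ is the least integer $R\ge1$ such that
$$h(u)\le\ve\max(R,|u|)\quad\text{for }|u|\le L .$$
If $R\ge2$, then by minimality the point has a \emph{peak}: some $v\in[-L,L]$ with $|v|<R$ and $h(v)>\ve(R-1)$. We write $X_R$, $X_{\le R}$, and so on, for the points of the indicated types.

\begin{lem}\label{type}
Let $R\ge2$, and suppose that the peaks of points of type $R$ satisfy $|v|+4\ve R\le L$. Then on the window $[-L,L]\cap[-2R,2R]$,
$$\U_{X_R,Y_{\le R}}+\U_{X_{\le R},Y_R}\ll Re^{-c\ve R}.$$
\end{lem}

\begin{proof}
We may assume that $\ell=\ve R$ is large. Divide the points of type $R$ into $O(R)$ classes according to the integer nearest to a peak. Lemma \ref{exc} applies to each class.
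\end{proof}

We recall Beurling's gap theorem \cite[Ch.~VII, \S A]{Ko}. Let $\mu$ be a finite complex measure on $\R$ that vanishes on disjoint intervals $(a_j,b_j)$, with $0<a_j\to\infty$ and $\sum(b_j-a_j)^2/a_j^2=\infty$. If $\hat\mu$ vanishes on an interval, then $\mu=0$.

When $b_j-a_j\gg a_j$, the same holds for a tempered distribution $\mu$. To see this, apply the theorem to $(\mu*\alpha)\hat\alpha$, where $\alpha\in C_c^\infty$ runs through an approximate identity.

\begin{prop}\label{soft}
Consider a sequence of data $(g_1,g_2,X,Y,L)$ with $L\to\infty$, in which the maximum of all profiles on $[-L,L]$ is $o(L)$. Then $\U(-L,L)\to0$.
\end{prop}

\begin{proof}
Suppose not. Along a subsequence there are unit vectors $f$ with spectrum in $Y(e^{-L})$ and $\|f\|_{L^2(X(e^{-L}))}\gg1$. Choose $L_1\to\infty$ such that $L_1=o(L)$ and the profiles are $o(L_1)$.

\emph{Step 1: an almost exact solution.}
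The norm of $f$ on $X(e^{-u})$ is monotone in $u$. So it changes by $o(1)$ on some subinterval of $[-L,L]$ of length $5L_1$. After a dilation this subinterval is $[-4L_1,L_1]$.

Let $\Psi$ be the convolution of $1_{X(e^{3L_1})}$ with a probability density proportional to $\zeta(e^{-2L_1}x)$. Then $0\le\Psi\le1$, and $\Psi$ is $1-o(1)$ on $X(e^{-L_1})$ and $o(1)$ off $X(e^{4L_1})$. Hence $F=\Psi f/\|\Psi f\|_2$ has spectrum in $Y(e^{-L_1})$, and its part $F'$ outside $X(e^{-L_1})$ satisfies $\|F'\|_2\le\varrho$ for some positive $\varrho\to0$.

\emph{Step 2: removing the deep excursions.}
Take types with slope $\ve_0$ on $[-L_1,L_1]$. They are all $o(L_1)$, so Lemma \ref{type} applies. Summing it over $R>R_0$, with $R_0$ a large constant, shows that $\U_{X_{>R_0},Y}$ and $\U_{X,Y_{>R_0}}$ are at most $\frac1{10}$ on this window. Thus $F$ has norm at most $\frac1{10}+o(1)$ outside $X_{\le R_0}(1)$. The same holds for its unitary Fourier transform outside $Y_{\le R_0}(1)$.

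\emph{Step 3: passing to a limit.}
Let $VF(x,\xi)=\int F(y)\zeta_0(y-x)e^{-iy\xi}dy$, where $\zeta_0\in C_c^\infty(\R)$ is normalized so that $V$ is an isometry. By Step 2, for a large constant $C$, half of the mass of $|VF|^2$ lies in $X_{\le R_0}(C)\times Y_{\le R_0}(C)$. Let $W=(1+|x|+|\xi|)^{-3}$. Comparing integrals, we find a point of this set at which
$$0<W*\big(|VF|^2+\varrho^{-1}|VF'|^2\big)\ll|VF|^2 .$$
Translate $X$ and $Y$ so that this point is the origin, and rescale $F$ so that $VF(0,0)=1$. Then $\iint W|VF|^2\ll1$ and $\iint W|VF'|^2\to0$. Since $V$ maps Schwartz functions to Schwartz functions, a subsequence of $F$ converges to a tempered distribution $F_\infty\ne0$, while $F'\to0$.

\emph{Step 4: gaps.}
Some $x\in X$ has $|x|\le C$ and $h_x(0)\ll1$. By Lemma \ref{thin}, $X$ misses an interval of length $\gg1$ in $[x-1,x+1]$. Passing to a subsequence, we see that $F_\infty$ vanishes on an interval.

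Some $\xi\in Y$ has $|\xi|\le C$ and type at most $R_0$. A geodesic that stays in a horoball for time $u$ reaches logarithmic height $u/2-O(1)$. So for each large $j$, once $L_1\ge2\cdot3^j$, there is $u_j\in[3^j,2\cdot3^j]$ with $h_\xi(u_j)=0$. By Lemma \ref{thin}, $Y$ misses an interval of length $\gg e^{u_j}$ in $\xi+[e^{u_j}/2,e^{u_j}]$. Along a diagonal subsequence these intervals converge, and $\hat F_\infty$ vanishes in the interiors of their limits. Beurling's theorem gives $F_\infty=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fup}]
We find $\ve,\beta>0$ for which the following holds. If $\alpha,\alpha'\ge0$ and all profiles satisfy
$$h(u)\le\ve\min(\alpha+u-a,\ \alpha'+b-u)\quad\text{on }[a,b],$$
then $\U(a,b)\le2E$, where $E=e^{-\beta(b-a-10\alpha-10\alpha')}$. The theorem is the case $\alpha=\alpha'=(b-a)/40$.

Let $C_1\ge1$ be the constant in Lemma \ref{sub} for a product of three factors, and let $C_2$ be the constant in Lemma \ref{type}. By Proposition \ref{soft}, we can choose $\ve\le\ve_0$ so that for all large $R_0$, profiles bounded by $\ve R_0$ on $[-R_0,R_0]$ imply $\U(-R_0,R_0)\le1/(100C_1)$. Fix such an integer $R_0\ge10$ with
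$$\sum_{R>R_0}C_2Re^{-c\ve R/2}\le\frac1{100C_1}.$$
Then choose $\beta$ with $100\beta\le c\ve$ and $e^{50\beta R_0}\le2$.

Take $[a,b]=[-L,L]$ and induct on $\lceil L\rceil$. The claim is trivial if $L\le4R_0$ or $\alpha+\alpha'\ge L/5$, so assume neither holds. A peak $v$ of a point of type $R$ satisfies $|v|<R$ and $R-1<\frac65L-|v|$. Hence $|v|+4\ve R\le L$, and Lemma \ref{type} applies. By subadditivity,
$$\U_{X,Y}\le\U_{X_{\le R_0},Y_{\le R_0}}+\sum_{R>R_0}\big(\U_{X_R,Y_{\le R}}+\U_{X_{\le R},Y_R}\big).$$

In a term with $R_0\le R\le L/4$, cut the window at $\pm2R$ and use Lemma \ref{sub}. The two outer windows satisfy the inductive hypothesis with the constant $2R$ at the new ends. Together they contribute at most $4e^{44\beta R}E$. The middle window contributes at most $1/(100C_1)$ in the first term, and at most $C_2Re^{-c\ve R}$ in the others. So these terms add up to at most $\frac8{100}E+\frac4{100}E$.

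A term with $R>L/4$ is at most $C_2Re^{-c\ve R}\le C_2Re^{-c\ve R/2}E$. These terms add up to at most $E/100$, which completes the induction.
\end{proof}

\section{The Eisenstein distribution at high frequency}

Put $k=k_0+5$.

\begin{thm}\label{high}
There are $\eta_0,C>0$ such that for $\frac12-\eta_0\le\Re s\le2$ and $|t|\ge C$, the distribution $w_s$ is holomorphic and
$$|w_s(f)|\le|t|^C\|f\|_{C^{k+1}} .$$
If $\G$ has cusps, then $\eta_0$ and $C$ are uniform for $v_0$ in a compact set of vectors with directions outside $\Lambda$.
\end{thm}

By conjugation we may take $t\ge1$. Let $P_\omega$ be the projection of $L^2(\T)$ to frequencies at most $\omega$. If $s$ is not a pole, the number
$$\cN(s)=\max_\sigma\sup_{\omega\ge t}\,(\omega/t)^{-k}\|P_\omega w_s^\sigma\|_2$$
is finite. A dyadic decomposition gives
\begin{equation}\label{sob}
|w_s^\sigma(\phi)|\ll\cN(s)\sum_{j\le k+1}t^{-j}\|\phi^{(j)}\|_2 .
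\end{equation}
Finitely many $\G$-translates of bounded intervals in the charts cover the circle, so $|w_s(f)|\ll\cN(s)\|f\|_{C^{k+1}}$. It therefore suffices to prove $\cN(s)\le t^C$ away from the poles, as the poles are then removable.

Suppose that this fails for all $\eta_0$ and $C$. Then there is a sequence of points $s$, and of vectors $v_0$ in the uniform statement, with
$$t\to\infty,\qquad\tfrac12-o(1)\le\Re s\le2,\qquad\log\cN(s)/\log t\to\infty .$$
Put $w=w_s/\cN(s)$. Choose $T\ge t$ and a chart $\sigma_0$ with $\|P_Tw^{\sigma_0}\|_2\ge\frac12(T/t)^k$.

In the rest of this section all objects depend on the index of the sequence, and we pass to subsequences freely. To bound a sum of $T^{o(1)}$ terms, we bound the largest one. We use the following conventions.
\begin{itemize}
\item $A\lap B$ means $A\le T^{o(1)}B$.
\item A quantity is \emph{negligible} if it is $O_j(T^4t^{-j})$ for every $j$.
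\item A function $\phi$ on $\T$ is \emph{$\omega$-smooth} if $\|\phi^{(j)}\|_2\lap\omega^j$ for each $j\ge0$. When $\T=\R$, we also require its support to lie in a fixed interval.
\end{itemize}
The normalized conjugate of $P_Tw^{\sigma_0}$, cut off if $\T=\R$, is a $T$-smooth function $\phi_0$ with
\begin{equation}\label{big}
|w^{\sigma_0}(\phi_0)|\gg(T/t)^k .
\end{equation}
On the other hand, \eqref{sob} and the inequality $\|\phi^{(j)}\|_2^2\le\|\phi\|_2\|\phi^{(2j)}\|_2$ give
\begin{equation}\label{small}
|w^\sigma(\phi)|\lap\|\phi\|_2^{1/2}\lap1\quad\text{for $t$-smooth }\phi .
\end{equation}

\subsection{Transfer to the unit scale}
The next lemma cuts a function into pieces of length $r$ and expands each piece by an element of $\G$. Part (4) is a large sieve inequality. Here $\sigma_0$ may be any chart.

\begin{lem}\label{tr}
Let $\phi$ be $\omega$-smooth, where $\omega\le T$, and let $1/\omega\le r=o(1)$. Up to a negligible error, $w^{\sigma_0}(\phi)$ is a sum of $O(\log^2T)$ terms $w^\sigma(\Phi)$, with
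$$\Phi(x)=\sum_\nu\sum_{j\in\cZ}a_\nu(x-j)\,|x-j-\theta_\nu|^{-2it}.$$
Each term has a sign $\pm$ and parameters $Q,m$. Put
$$\lambda=\min(r,Q^{-2}m^{-1}),\qquad\mu=\min(1/\omega,\lambda),\qquad J=\lambda Q^2m^2 .$$
Then the following hold.
\begin{enumerate}
\item $1\le Q\ll r^{-1/2}$, $Q^2m^2\gg1/r$, and $m\ge J\gg\h(\sigma_0(x+ir))$ for some $x\in\supp\phi$. If there are no cusps, then $m\ll1$.
\item Each $a_\nu$ is supported in an interval of length $O(J)$ on which $\pm(x-\theta_\nu)\asymp m$, and
$$\sum_\nu\|a_\nu^{(i)}\|_2^2\lap\min(1,\omega\lambda)\,(\mu Q^2m^2)^{-2i}\quad\text{for each }i\ge0 .$$
\item Fix $\nu$, and let $(\nu',j)$ run over the pairs for which the supports of $a_\nu$ and $a_{\nu'}(\cdot-j)$ meet. The values of $d=\theta_\nu-\theta_{\nu'}-j$ are $\gg Q^{-2}$ apart, and each is taken $O(1)$ times.
\item $(\min(1,\omega\lambda)+\omega/t)^{-1/2}\,\Phi$ is $\omega'$-smooth, where $\omega'=1+t/m+\omega/(Qm)^2$.
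\end{enumerate}
\end{lem}

\begin{proof}
Lift $\phi$ to a bounded interval by a fixed partition of unity. Write it as $\sum\phi_I$, using a smooth partition of unity on intervals $I$ of length $r$. By \eqref{off}, the intervals that miss $\Lambda^{\sigma_0}(r)$ make a negligible contribution.

For each other $I$ with $\phi_I\neq0$, take $x_I\in\supp\phi_I$ and choose $g=\sigma^{-1}\gamma\sigma_0$ with $\Im g(x_I+ir)\asymp\h(\sigma_0(x_I+ir))$. Since $r=o(1)$, the element $g$ does not fix $\infty$. In the notation of \eqref{mob},
\begin{equation}\label{ht}
\frac r{q^2(|x_I-p|+r)^2}\asymp\h(\sigma_0(x_I+ir))\ge1 .
\end{equation}
Let $m_0=T^3$ if there are cusps, and let $m_0$ be a large constant if not. By a dyadic partition of unity in $gx-\theta$, split $\phi_I$ into pieces $\phi_\nu$ on which $\pm(gx-\theta)\asymp m\le m_0$, and a tail on which $|gx-\theta|\ge m_0/2$.

\emph{The tails.}
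A tail is a function $f\in V_s$ with $f^\sigma(x)=|qx|^{-2s}H(x)$, where we measure $x$ from $\theta$. The function $H$ vanishes for $|x|<m_0/2$. If there are no cusps, $f^\sigma$ vanishes on the support of $w^\sigma$. Then only a vector of $\G v_0$ parallel to $\sigma e_1$ can contribute. There is at most one such vector, and after division by $\cN(s)$ its contribution is negligible.

If there are cusps, then $|H|\lap T^{1/2}$, and $|(x\partial_x)^jH|\lap T^{1/2}m_0/|x|$ for $j\ge1$. Let $f_i$ be the dyadic pieces of $f^\sigma$, and let $b_s$ be the mean of $w_s^\sigma$. For $\Re s>1$, integration by parts gives
$$w_s(f)=\sum_{v\parallel\sigma e_1}f(v)+\sum_i(w_s^\sigma-b_s)(f_i)+\frac{b_s\,q^{-2s}}{(2s-1)^j}\int|x|^{-2s}(x\partial_x)^jH\,dx .$$
For fixed $H$ and $j\ge1$, the right side continues to $\Re s>0$, so the identity holds at our $s$. Divide it by $\cN(s)$. The first term is negligible as before. If $f_i$ lives on $|x|\asymp m_i$, then each derivative of $f_i$ gains $t/m_i\ll m_i^{-2/3}$. Hence the second term is $O(T^{-j})$ for all $j$. The third is $\lap T^2t^{-j}$. There are $O(T)$ tails, so their sum is negligible.

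\emph{The other pieces.}
Group the nonzero $\phi_\nu$ according to $\sigma$, the sign, $m$, and the dyadic size $Q$ of $q$. Apply \eqref{inv} with $g=g_\nu$, and periodize. This gives $\Phi$, with
$$\theta_\nu=g_\nu\infty,\qquad a_\nu(x)=q^{-2it}|q(x-\theta_\nu)|^{-2\Re s}\phi_\nu(g_\nu^{-1}x).$$
The piece $\phi_\nu$ lives on an interval of length $O(\lambda)$, on which $|x-p|\asymp Q^{-2}m^{-1}$ and $g_\nu'\asymp Q^2m^2$. In particular $Q^{-2}m^{-1}\ll|x_I-p|+r$. Together with \eqref{ht}, this gives (1).

Within a group, each $I$ supplies at most one piece. Therefore $\sum\|\phi_\nu^{(i)}\|_2^2\lap\min(1,\omega\lambda)\mu^{-2i}$. When $\lambda<1/\omega$, we have used here Sobolev's inequality on intervals of length $1/\omega$. The change of variable multiplies $L^2$-norms by $O((Qm)^{1-2\Re s})\lap1$, and (2) follows.

The points $\theta_{\nu'}+j$ are base points of horoballs of diameter $\asymp Q^{-2}$, which gives the separation in (3). Such a point determines $n_jg_{\nu'}$ up to right multiplication by $n_i$ with $i\in\cZ$. The overlap of the supports then confines $I_{\nu'}$, modulo $\cZ$, to an interval of length $O(r)$. This proves (3).

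For (4), unfolding gives
\begin{equation}\label{unf}
\|\Phi\|_2^2=\sum_{\nu,\nu',j}\int_\R a_\nu(x)\overline{a_{\nu'}(x-j)}\,e^{-2it\varphi(x)}dx,\qquad\varphi=\log\Big|\frac{x-\theta_\nu}{x-\theta_{\nu'}-j}\Big| .
\end{equation}
Both differences in $\varphi$ have the same sign and size $\asymp m$. So on the support of the integrand,
\begin{equation}\label{ph}
|\varphi^{(i)}|\asymp_i|d|\,m^{-i-1}\qquad(i\ge1).
\end{equation}
Each integration by parts gains a factor $(t|d|\mu Q^2)^{-1}$. For fixed $\e>0$, the terms with $|d|>T^\e/(t\mu Q^2)$ thus contribute less than any power of $1/T$. By (3), each $\nu$ occurs in $O(1+T^\e/(t\mu))$ other terms. Cauchy--Schwarz and (2) now give
$$\|\Phi\|_2^2\lap\big(1+1/(t\mu)\big)\min(1,\omega\lambda)=\min(1,\omega\lambda)+\omega/t .$$
Finally, $\Phi^{(i)}/\omega'^i$ is a sum of the same form, with amplitudes that satisfy (2). This proves (4).
\end{proof}

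Suppose that $T\ge t^{1+\e}$ for some fixed $\e>0$. Apply the lemma to $\phi_0$ with $\omega=T$ and $r=t/T$. Then $\omega'\ll t$, so \eqref{small} gives
$$|w^{\sigma_0}(\phi_0)|\le T^{o(1)}(T/t)^{1/2}+O(T^4t^{-5}).$$
This contradicts \eqref{big}. Hence $T=t^{1+o(1)}$. From now on, $\phi_0$ is $t$-smooth and negligible quantities are $O(t^{-j})$ for all $j$.

\subsection{Removing the cusps}

\begin{prop}\label{low}
Suppose that $\G$ has cusps. For each $0<\e\le1$ there is $c>0$ such that $|w^\sigma(\phi)|\lap t^{-c}$ for all $t^{1-\e}$-smooth $\phi$ and all charts $\sigma$.
\end{prop}

\begin{proof}
Suppose first that $\e\ge1-\kappa/2$. Then $\|\phi\|_\infty\lap t^{\kappa/4}$, so $\|\Omega_t\phi\|_2\lap t^{-\kappa/4}$. The claim follows from \eqref{off} and \eqref{small}.

For smaller $\e$, it suffices to deduce the claim from the claim for $\min(1,3\e/2)$. Put $M=t^\e$ and $B=M^{1/20}$. Apply Lemma \ref{tr} with $\omega=t/M$ and $r=1/\omega$, and consider one term $\Phi$.

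If $m\ge M^{3/2}$, then $\omega'\ll1+t^{1-3\e/2}$, and we are done. If $\omega\lambda\le1/B$, then $\|\Phi\|_2^2\lap1/B$, and \eqref{small} applies. So assume that
$$m\le M^{3/2},\qquad\lambda t\ge M/B .$$
By \eqref{off}, we may replace $\Phi$ by the $t$-smooth function $\Omega_B\Phi$. By \eqref{small}, it is enough to save a power of $t$ in $\|\Omega_B\Phi\|_2^2$. This quantity is \eqref{unf} with the factor $\Omega_B^2$ inserted.

Here $\mu Q^2m^2=J$. So by Lemma \ref{tr}(2) there are numbers $\alpha_\nu$ with
$$\sum\alpha_\nu^2\lap1,\qquad|a_\nu|+J|a_\nu'|\ll\alpha_\nu J^{-1/2}.$$
Since $J\gg1$, the terms with $d=0$ contribute $\lap B^{-\kappa}$, by \eqref{omega}. If $|d|>B^2m^2/t$, each integration by parts gains $1/B$, so these terms are negligible.

In the remaining terms, expand $\Omega_B^2$ in its Fourier series, whose coefficients have absolute sum $O(B)$. A linear phase does not change $\varphi''$. So by \eqref{vdc} and \eqref{ph}, each term is
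$$\ll B\,\alpha_\nu\alpha_{\nu'}J^{-1}\big(m^3/(t|d|)\big)^{1/2}.$$
For fixed $\nu$, Lemma \ref{tr}(3) gives $\sum|d|^{-1/2}\ll Q^2(B^2m^2/t)^{1/2}$. The total is therefore
$$\lap\frac{B^2Q^2m^{5/2}}{Jt}=\frac{B^2m^{1/2}}{\lambda t}\le B^3M^{-1/4}=M^{-1/10}.\qedhere$$
\end{proof}

Let $\Lambda_\e^\sigma$ be the set of $x\in\Lambda^\sigma$ such that $\h(\sigma(x+ir))\le t^\e$ for all $r\in[1/t,1]$.

\begin{cor}\label{cut}
Let $0<\e\le1$. There are $c>0$ and a function $0\le\chi_\e\le1$ on $\T$, supported in $\Lambda_\e^\sigma(C/t)$ and with $|\chi_\e^{(j)}|\ll_jt^j$, such that
$$|w^\sigma(\phi)-w^\sigma(\chi_\e\phi)|\lap t^{-c}\quad\text{for all $t$-smooth }\phi .$$
\end{cor}

\begin{proof}
Take a smooth partition of unity on intervals of length $\asymp1/t$. Let $\chi_\e$ be the sum of the members whose supports meet $\Lambda_\e^\sigma(1/t)$. By \eqref{off}, the members whose supports miss $\Lambda^\sigma(1/t)$ are negligible. If there are no cusps, nothing else remains.

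To each remaining member we can assign a scale $r=2^i/t\ll t^{-\e}$ such that $\h(\sigma(x+ir))\gg t^\e$ on its support. There are $O(\log t)$ such scales. For each one, apply Lemma \ref{tr} with $\omega=t$ to the corresponding part of $\phi$. All the terms have $m\gg t^\e$, so they are $t^{1-\e}$-smooth. Now use Proposition \ref{low}.
\end{proof}

\subsection{Proof of Theorem \ref{high}}
Fix $\e=\min(1/100,\ve_1/20)$, with $\ve_1$ from Theorem \ref{fup}. We show that $|w^{\sigma_0}(\phi_0)|\lap t^{-c}$ for some $c>0$, which contradicts \eqref{big}.

By Corollary \ref{cut}, we may replace $\phi_0$ by $\chi_\e\phi_0$. Apply Lemma \ref{tr} to this function, with $\omega=t$ and $r=t^{-1/4}$. Proposition \ref{low} disposes of the terms with $m\ge t^\e$. In the other terms,
\begin{equation}\label{Q}
t^{-1/4}\ll Q^{-2}\ll t^{-1/4+2\e},\qquad\mu Q^2m^2\gg t^{-3/4}.
\end{equation}
By Corollary \ref{cut} in the chart $\sigma$, and by \eqref{small}, it suffices to save a power of $t$ in $\|\chi_\e\Phi\|_2$.

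Let $\chi$ be a smooth bump on an interval of length $t^{-2/3}$ about a point $x_0$. Consider a nonzero summand of $\chi\Phi$, and put $\theta=\theta_\nu+j$. Then $1\ll|\theta-x_0|\ll t^\e$. Linearize the phase at $x_0$ and use \eqref{Q}. The summand becomes $e^{i\xi_\theta x}$ times a function whose $i$-th derivative has norm $\lap t^{3i/4}$, where
$$\xi_\theta=\frac{2t}{\theta-x_0}.$$
Apply $n_jg_\nu$ to a point of $\Lambda^{\sigma_0}$ at distance $\gg1$ from $p=g_\nu^{-1}\infty$. This gives $\theta'\in\Lambda^\sigma$ with $|\theta-\theta'|\ll Q^{-2}$, so that $|\xi_\theta-\xi_{\theta'}|\ll t^{3/4+2\e}$. Let $Y$ be the set of all these $\xi_{\theta'}$. Up to an error of negligible $L^2$-norm, $\chi\Phi$ has spectrum in $Y(t^{4/5})$. Also, $-Y$ lies in the image of $\Lambda^\sigma$ under the element $x\mapsto2t/(x_0-x)$ of $G$.

We apply Theorem \ref{fup} to $X=\Lambda_\e^\sigma$ and $-Y$, with $e^a=t^{4/5}$ and $e^b=t^{9/10}$. The profiles of $X$ are at most $\e\log t$ on $[a,b]$, by definition.

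For $u\in[a,b]$, the profile of $-\xi_{\theta'}$ at $u$ is $\log\h(\sigma(\theta+iy))+O(1)$, where $y=e^u|\theta'-x_0|^2/2t$. Here we have used that $t^{-1/5}\ll y\ll t^{-1/10+2\e}$, so that $y$ is much larger than $|\theta-\theta'|$ and much smaller than $|\theta'-x_0|$. By \eqref{mob},
$$\h(\sigma(\theta+iy))=\h(\sigma_0(p+iy')),\qquad y'=\frac1{q^2y},\qquad t^{-3/20-2\e}\ll y'\ll t^{-1/20+2\e}.$$
The piece $\phi_\nu$ of $\chi_\e\phi_0$ is nonzero. So there is a point of $\Lambda^{\sigma_0}_\e$ within $O(Q^{-2})=o(y')$ of $p$. Hence this profile is at most $\e\log t+O(1)$, and the hypothesis of Theorem \ref{fup} holds.

Since $\chi_\e$ is supported in $X(e^{-b})$, we obtain
$$\|\chi_\e\chi\Phi\|_2\le2t^{-\beta_1/10}\|\chi\Phi\|_2+O(t^{-10}).$$
Sum the squares over $O(t^{2/3})$ bumps $\chi$ that cover a period, or the support of $\Phi$ if $\T=\R$. This gives $\|\chi_\e\Phi\|_2\lap t^{-\beta_1/10}+t^{-9}$, as required. \qed

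\section{Equidistribution of a closed horocycle}

\begin{proof}[Proof of Theorem \ref{main}]
Take $v_0=e_1$. Put $F_\ell(n_xa_yk_\vartheta)=y^se^{-2i\ell\vartheta}$ and
$$E_\ell(g,s)=\sum_{\gamma\in(N\cap\G)\ba\G}F_\ell(\gamma g).$$
Then $E_\ell(g,s)=w_s(f\circ g^{-1})$, where $f\in V_s$ equals $e^{-2i\ell\vartheta}$ at $(\cos\vartheta,\sin\vartheta)$. Let $\psi$ be supported in a $K$-invariant compact set $\mathcal D$, and let $\psi_\ell$ be its component of weight $2\ell$. For $\Re s>1$, unfolding gives
\begin{equation}\label{mel}
\cM_\psi(s):=\int_0^\infty\psi^N(a_y)\,y^{s-2}dy=\sum_\ell\int_{\G\ba G}\psi_\ell(g)E_\ell(g,s)\,dg .
\end{equation}
If $\mathsf X$ is the generator of $a_{e^u}$, then $\cM_{\mathsf X\psi}=(1-s)\cM_\psi$.

By Proposition \ref{cont} and Theorem \ref{high}, after decreasing $\eta_0$, the only poles of $w_s$ in $\frac12-\eta_0\le\Re s\le2$ are simple poles at the $s_j$ and possibly at $\frac12$. Put $\tau=1+|t|$. In this strip, away from the poles,
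\begin{equation}\label{poly}
\|E_\ell(\cdot,s)\|_{L^2(\mathcal D)}\ll(\tau+|\ell|)^{C}.
\end{equation}
So $\cM_\psi$ continues to the strip and decays faster than any power of $\tau$. By Mellin inversion, for $0<\eta\le\eta_0$,
$$\psi^N(a_y)=\sum_jc_j(\psi)y^{1-s_j}+c_*(\psi)y^{1/2}+\frac1{2\pi i}\int_{\Re s=1/2-\eta}\cM_\psi(s)\,y^{1-s}ds ,$$
where $c_j(\psi)$ and $c_*(\psi)$ are the residues of $\cM_\psi$. Comparison with \eqref{lo} identifies $c_0$. It remains to bound the integral in terms of $\cS_2(\psi)$.

The Casimir operator $\cC=-y^2(\partial_x^2+\partial_y^2)+y\partial_x\partial_\vartheta$ is self-adjoint on $L^2(\G\ba G)$. Its spectrum in $(0,\frac14)$ consists of the points $s_j(1-s_j)$. As in \eqref{eis}, for $\Re s>1$ and then by continuation for $\Re s>\frac12$,
$$E_\ell=\chi F_\ell-(\cC-s(1-s))^{-1}[\cC,\chi]F_\ell,\qquad\|[\cC,\chi]F_\ell\|_2\ll\tau+|\ell| .$$
For small $\eta$, the resolvent has norm $O_\eta(1/\tau)$ on $\Re s=\frac12+\eta$. Thus $\|E_\ell\|_{L^2(\mathcal D)}\ll1+|\ell|/\tau$ on that line.

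Let $\Re s'=\frac12-\eta$, and apply the three lines theorem to $(s-\frac12)e^{(s-s')^2}E_\ell(\cdot,s)$ on $\frac12-\eta_0\le\Re s\le\frac12+\eta$. The bound \eqref{poly} enters with the exponent $2\eta/(\eta+\eta_0)$. So for small $\eta$,
$$\|E_\ell(\cdot,s)\|_{L^2(\mathcal D)}\ll(\tau+|\ell|)^{1/4}(1+|\ell|/\tau)\qquad\text{on }\Re s=\tfrac12-\eta .$$

For $s$ on this line, write $\psi=\psi'+\psi''$ with $\psi'=\sum_{|\ell|\le\tau}\psi_\ell$. The function $\mathsf X^2\psi'$ has components only for $|\ell|\le\tau+2$, and its $L^2$-norm is $O(\cS_2(\psi))$. By \eqref{mel} and Cauchy--Schwarz,
\begin{align*}
|\cM_{\psi'}(s)|&=|1-s|^{-2}|\cM_{\mathsf X^2\psi'}(s)|\ll\tau^{-2}\tau^{1/4}\tau^{1/2}\,\cS_2(\psi),\\
|\cM_{\psi''}(s)|&\ll\tau^{-1}\sum_{|\ell|>\tau}|\ell|^{5/4}\|\psi_\ell\|_2\ll\tau^{-5/4}\,\cS_2(\psi).
\end{align*}
Both bounds are integrable in $t$, and the theorem follows.
\end{proof}

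\section{Applications to resonances and counting}

\begin{proof}[Proof of Theorem \ref{gap}]
By \cite{BD}, we may assume that $S$ has cusps. We use the standard expression for $R(s)-R(1-s)$ in terms of Eisenstein series \cite[Ch.~7]{Bo}. Its kernel is a sum over the cusps, plus an integral over the boundary circles of the funnels, of products $E_{v_0}(z,s)E_{v_0}(z',1-s)$. Here $E_{v_0}$ is the Poisson transform of the distribution $w_s$ attached to $v_0$, and the coefficients are holomorphic for non-real $s$.

In the integral, $v_0$ ranges over a compact set of vectors with directions outside $\Lambda$. So by Theorem \ref{high}, this kernel is holomorphic for $|\Re s-\frac12|<\eta_0$ and large $|t|$. For non-real $s$ with $\Re s\le\frac12$, the operator $R(1-s)$ is holomorphic. Hence $R(s)$ has no poles with $\Re s>\frac12-\eta_0$ and $|t|$ large. By meromorphy, only finitely many poles remain in that half-plane.
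\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
Choose $\psi_0\in C_c^\infty(G)$ with $F(ge_1)=\int\psi_0(gn_x)\,dx$, and put $\psi(g)=\sum_{\gamma\in\G}\psi_0(\gamma g)$. Unfolding and the relation $n_xa_y=a_yn_{x/y}$ give
$$\psi^N(a_y)=y\sum_{v\in\G e_1}F(\sqrt y\,v).$$
Now apply Theorem \ref{main} with $y=R^{-2}$.
\end{proof}

\end{document}
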